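\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation and remark}[theorem]{Notation and Remark}

\newcommand{\Gm}{{\mathfrak m}}
\newcommand{\Gn}{{\mathfrak n}}
\newcommand{\Ga}{{\mathfrak a}}
\newcommand{\Gq}{{\mathfrak q}}
\newcommand{\Hilb}{{\rm H}}
\newcommand{\EE}{{\mathbb E}}
\DeclareMathOperator{\length}{length}

\begin{document}

\title[Complete intersections with decreasing Hilbert functions]
{Complete intersections with decreasing Hilbert functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hilbert function of a local complete intersection
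can decrease, in every positive dimension.
In dimension one this happens in embedding dimension $n$
if and only if $n\geq 4$.
This settles the monotonicity problem of Sally and Rossi
for one-dimensional complete intersections and Gorenstein rings
in every embedding dimension.
There are examples among monomial curves
and, in every dimension at least two, among normal domains.
We also obtain Artinian local complete intersections
without the Sperner property.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{HW} Harima and Watanabe related two conditions
on multiplication by a general element $x$:
the $\Gm$-fullness $\Gm I:x=I$ of an ideal $I$,
and the weak Lefschetz property.
For the powers of the maximal ideal of a local ring $(R,\Gm)$,
the first condition is itself of Lefschetz type.
If $\Gm^{i+1}$ is $\Gm$-full,
then multiplication by $x$ on the tangent cone is injective in degree $i$,
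and the Hilbert function $\Hilb(R,i)=\dim \Gm^i/\Gm^{i+1}$ satisfies
\begin{align}\label{monotone}
\Hilb(R,i)\leq \Hilb(R,i+1).
\end{align}

Statements of this kind are expected above all for complete intersections.
An Artinian standard graded complete intersection in characteristic zero
is conjectured to have the weak Lefschetz property (see \cite{HMNW} and \cite{BMMN}).
Its main numerical consequence, the Sperner property,
follows by \cite{HWW} from the Eisenbud--Green--Harris conjecture,
of which a proof was recently given in \cite{EGH}.
For a local complete intersection of positive dimension,
the corresponding numerical question is whether (\ref{monotone}) always holds.

This question has a long history.
Herzog and Waldi \cite{HeWa} found a one-dimensional Cohen--Macaulay ring
for which (\ref{monotone}) fails.
Sally \cite{Sally} conjectured that it holds in small embedding dimension,
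and Elias \cite{Elias} proved it in embedding dimension three.
Orecchia \cite{Or} and Gupta and Roberts \cite{GR}
gave Cohen--Macaulay counterexamples in all larger embedding dimensions.
Puthenpurakal \cite{Pu} proved (\ref{monotone})
for complete intersections of codimension two and positive dimension,
and it is known for many Gorenstein and complete intersection
monomial curves (\cite{AM}, \cite{AMS}).
Rossi (\cite{Rossi}, Problem 4.9) asked about one-dimensional Gorenstein rings.
Oneto, Strazzanti and Tamone \cite{OST} answered her question
with examples of large embedding dimension.
To our knowledge the problem has remained open for complete intersections,
and also for Gorenstein rings of embedding dimension four.

We show that the answer is negative in both cases.
Our results are the following.
\begin{enumerate}
\item[(a)]
There is a one-dimensional complete intersection of embedding dimension $n$
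for which (\ref{monotone}) fails if and only if $n\geq 4$.
Already for $n=4$ the Hilbert function can fall and rise any number of times.
\item[(b)]
The inequality (\ref{monotone}) fails for a complete intersection monomial curve
with at most seven generators.
\item[(c)]
For every $d\geq 2$ it fails for a normal complete intersection
of dimension $d$ with an isolated singularity.
\end{enumerate}
These are Theorems~\ref{first theorem}, \ref{second theorem} and \ref{third theorem}.
They hold in every characteristic.
Corollary~\ref{artinian} draws the consequences for Artinian rings.
The examples of embedding dimension four are defined by three forms
in variables of degrees $1,1,1,2$.
Thus they are close to being standard graded,
but we do not decide the Lefschetz conjecture in the standard graded case.

The idea behind (a) is simple.
Let $G$ be the coordinate ring of a complete intersection of $e$ points
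in ${\mathbb P}(1,1,1,2)$, with variables $Y_0,Y_1,Y_2,Z$.
Suppose that the projection of the points to ${\mathbb P}^2$
lies on no curve of degree $i+1$,
while $1$ and $Z$ already generate $G$ over $K[Y_0,Y_1,Y_2]$ in degrees above $i$.
Then $\Gm^{i+1}/Y_0\Gm^i$ is the space of binary forms of degree $i+1$,
and so $\Hilb(R,i)=e-i-2$.
We construct complete intersections for which this occurs
on a long interval of values of $i$.
The use of general points in this problem goes back to \cite{Or} and \cite{GR},
and the filtration in Lemma~\ref{weighted} is the one underlying
Green's partial elimination ideals \cite{Gr}.

In Section~2 we collect some facts on powers of ideals.
In Section~3 we prove (a).
In Section~4 we show how to transfer a decrease
from the Hilbert function of an ideal to that of a ring, and we prove (b).
In Section~5 we prove (c).

Throughout this paper $K$ is an infinite field,
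and local rings are complete Noetherian $K$-algebras with residue field $K$.
A complete intersection is a quotient of a power series ring over $K$
by a regular sequence.
The minimal number of generators of an ideal $I$ is denoted by $\mu(I)$.

\section{Some properties of powers of ideals}

\begin{definition}[\cite{Watanabe}, \cite{Watanabe2}]
An ideal $I$ of a local ring $(R,\Gm)$ is {\em $\Gm$-full}
if $\Gm I:x=I$ for some $x\in\Gm$.
An Artinian local ring has the {\em Sperner property}
if $\mu(I)\leq\max_i\mu(\Gm^i)$ for every ideal $I$.
\end{definition}

\begin{notation and remark}\label{basic}
Let $J$ be an $\Gm$-primary ideal of a local ring $(R,\Gm)$.
\begin{enumerate}
\item[(1)]
We put $J^i=R$ for $i\leq 0$ and define, for all integers $i$,
\begin{align*}
\lambda(J,i)=\length (R/J^i),\qquad \Hilb(J,i)=\length (J^i/J^{i+1}).
\end{align*}
Thus $\Hilb(R,i)=\Hilb(\Gm,i)$.
We say that $R$ has a {\em decreasing Hilbert function}
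if $\Hilb(R,i)>\Hilb(R,i+1)$ for some $i$.
In that case $\Gm^{i+1}$ is not $\Gm$-full, unless it is zero.
\item[(2)]
We say that the Hilbert function has {\em $v$ valleys} if there are integers
$i_0<j_1<i_1<\cdots<j_v<i_v$ with
$\Hilb(R,i_{s-1})>\Hilb(R,j_s)<\Hilb(R,i_s)$ for $s=1,\ldots,v$.
\item[(3)]
Suppose that $\dim R=1$ and that $x\in J$ is a nonzerodivisor.
Put $e=\length(R/xR)$.
Then $\length (R/x^bI)=be+\length(R/I)$ for every ideal $I$ of finite colength.
In particular $\length(J^i/xJ^i)=e$, so that for $i\geq 0$
\begin{align*}
\Hilb(J,i)=e-\length(J^{i+1}/xJ^i)\leq e.
\end{align*}
\item[(4)]
If $R'=R[V_1,\ldots,V_m]/(V_1^2,\ldots,V_m^2)$, then
\begin{align*}
\Hilb(R',i)=\sum_{j=0}^m\binom{m}{j}\Hilb(R,i-j).
\end{align*}
If $R$ is a complete intersection, then so is $R'$.
It has the same dimension, and its embedding dimension is larger by $m$.
\end{enumerate}
\end{notation and remark}

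\begin{lemma}\label{weighted}
Let $S=K[Y_0,Y_1,Y_2]$ with the standard grading,
and let $Z$ be a variable of degree $P\geq 2$.
Let $G\neq 0$ be a graded quotient of $S[Z]$,
and $R$ its completion at the homogeneous maximal ideal.
Put $E_s=S+SZ+\cdots+SZ^s\subset G$ for $s\geq 0$, and $E_s=0$ for $s<0$.
Then
\begin{align*}
\Hilb(R,i)=\sum_{s\geq 0}\dim_K (E_s/E_{s-1})_{i+s(P-1)}.
\end{align*}
\end{lemma}

\begin{proof}
Let $\Gm$ be the homogeneous maximal ideal of $G$.
A monomial of degree $j$ in which $Z$ has exponent $s$
is a product of $j-s(P-1)$ variables.
Hence
\begin{align*}
(\Gm^i)_j=(E_s)_j,\qquad\text{where } s=\left\lfloor\frac{j-i}{P-1}\right\rfloor .
\end{align*}
It follows that $(\Gm^i/\Gm^{i+1})_j$ is $(E_s/E_{s-1})_j$ if $j=i+s(P-1)$,
and is zero if $j-i$ is not divisible by $P-1$.
\end{proof}

The next lemma is a standard Bertini argument.

\begin{lemma}\label{bertini}
Let $R$ be a complete intersection of dimension $d\geq 1$,
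and let $L$ be a positive integer.
Then there is a complete intersection $R'$ of dimension $d$
with at most an isolated singularity such that
$\Hilb(R',i)=\Hilb(R,i)$ for all $i<L$.
\end{lemma}

\begin{proof}
Write $R=K[[X_1,\ldots,X_n]]/(f_1,\ldots,f_c)$ with $c=n-d$.
The values $\Hilb(R,i)$ for $i<L$ depend only on the $f_j$ modulo $(X)^L$.
Let $f_j'$ be the sum of the terms of $f_j$ of degree less than $L$,
and let $W$ be the span of the monomials of degrees $L$ and $L+1$.
At a point $p\neq 0$ over the algebraic closure of $K$,
the value and the first derivatives of an element of $W$
can be prescribed arbitrarily.
Consider the tuples $(g_j)\in W^c$ for which all $f_j'+g_j$ vanish at $p$
and have Jacobian rank less than $c$ there.
They form a set of codimension $c+(n-c+1)=n+1$.
Since $p$ has only $n$ parameters, a general tuple defines a scheme
which is smooth of dimension $d$ outside the origin.
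Take for $R'$ its complete local ring at the origin.
\end{proof}

\section{Complete intersections of embedding dimension four}

\begin{notation and remark}\label{construction}
Fix integers $q\geq 2$ and $P\geq 2$, and put $N=qP$ and $e=qN^2$.
\begin{enumerate}
\item[(1)]
For $t\geq 1$ and $r\geq 0$, let $W_{t,r}\subset K[y_1,y_2,z]$ be the span of
the monomials $y_1^\alpha y_2^\beta z^s$ with $\alpha+\beta\leq r$ and $s<t$.
Its dimension is $t\binom{r+2}{2}$.
Choose $q$ points $(a_l,b_l,c_l)\in K^3$, with distinct $c_l$,
such that every evaluation map
\begin{align*}
W_{t,r}\longrightarrow K^q
\end{align*}
has maximal rank.
General points have this property.
Indeed a general point imposes a nontrivial condition
on any nonzero space of polynomials.
Moreover only the finitely many pairs with $t,r\leq q$ need be considered,
since every other $W_{t,r}$ contains $W_{q,0}$ or $W_{1,q}$.
\item[(2)]
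Put $g(x,z)=\prod_{l=1}^q(z-c_lx)$.
By interpolation choose binary forms $p_1(x,z)$ and $p_2(x,z)$ of degree $q$
with $p_1(1,c_l)=a_l$ and $p_2(1,c_l)=b_l$ for all $l$.
Define
\begin{align*}
G=\frac{K[Y_0,Y_1,Y_2,Z]}
{\bigl(\,g(Y_0^P,Z),\ \ Y_1^N-p_1(Y_0^P,Z),\ \ Y_2^N-p_2(Y_0^P,Z)\,\bigr)}.
\end{align*}
With $\deg Y_j=1$ and $\deg Z=P$, the three equations are homogeneous of degree $N$.
Let $R=R(q,P)$ be the completion of $G$.
We use $S$ and $E_s$ as in Lemma~\ref{weighted}.
\item[(3)]
The ring $G$ is free over $K[Y_0]$, with basis
$Z^sY_1^\alpha Y_2^\beta$ for $0\leq s<q$ and $0\leq\alpha,\beta<N$.
Hence $R$ is a one-dimensional complete intersection of embedding dimension four,
$Y_0$ is a nonzerodivisor, and $\length(R/Y_0R)=e$.
The basis elements have degree less than $3N$.
Therefore $\dim_KG_j=e$ for all $j\geq 3N$.
\end{enumerate}
\end{notation and remark}

\begin{lemma}\label{free and full}
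With Notation~\ref{construction}, let $1\leq t\leq q$ and $r,r'\geq 0$.
\begin{enumerate}
\item[$(1)$]
If $t\binom{r+2}{2}\leq q$, then $1,Z,\ldots,Z^{t-1}\in G$
satisfy no nontrivial $S$-linear relation of degree less than $(r+1)N$.
\item[$(2)$]
If $(t+1)\binom{r'+2}{2}\geq q$, then $(E_t)_j=G_j$ for all $j\geq (r'+4)N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B=K[x,z]/(g)$ and $S'=K[x,y_1,y_2]$,
graded by $\deg x=\deg z=P$ and $\deg y_1=\deg y_2=N$.
Make $B$ an $S'$-algebra by $y_j\mapsto p_j$.
Embed $S'$ in $S$ by $x\mapsto Y_0^P$ and $y_j\mapsto Y_j^N$.
Then
\begin{align*}
G=S\otimes_{S'}B,
\end{align*}
and $S$ is free over $S'$ with a basis of monomials of degree less than $3N$.
Note also that evaluation at the points $(x,z)=(1,c_l)$
embeds each graded piece $B_j$ in $K^q$.

(1) Let $\sum_{s<t}f_sz^s=0$ be a homogeneous relation in $B$
of degree less than $(r+1)N$, with $f_s\in S'$.
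Then $\sum_s f_s(1,y_1,y_2)z^s$ belongs to $W_{t,r}$
and vanishes at the $q$ chosen points.
So it is zero, and since the $f_s$ are homogeneous, they are all zero.
By flatness, the relations over $S$ are generated by those over $S'$.
This proves (1).

(2) The space $W_{t+1,r'}$ maps onto $K^q$.
Each of its monomials gives an element of $B$
whose degree is a multiple of $P$ and is at most $r'N+tP\leq (r'+1)N$.
Multiplying by powers of $x$, we see that $B/(S'+S'z+\cdots+S'z^t)$
vanishes in degrees at least $(r'+1)N$.
Its tensor product with $S$ is $G/E_t$,
which therefore vanishes in degrees at least $(r'+4)N$.
\end{proof}

\begin{proposition}\label{formula}
Let $R=R(q,P)$, and suppose that $t\geq 1$ and $r,r'\geq 0$ satisfy
\begin{align*}
t\binom{r+2}{2}\leq q\leq (t+1)\binom{r'+2}{2}.
\end{align*}
Put $\delta_t=(P-1)\binom{t+1}{2}$.
Then, for $(r'+4)N\leq i\leq rN$, we have
\begin{align}\label{exact}
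e-\Hilb(R,i)=\sum_{s=0}^{t-1}
\left[\binom{i-s+2+(t-s)(P-1)}{2}-\binom{i-s+2}{2}\right].
\end{align}
On this interval $\Hilb(R,i)$ drops by exactly $\delta_t$ at each step, and
\begin{align}\label{estimate}
\delta_t(i-N)\leq e-\Hilb(R,i)\leq\delta_t(i+N).
\end{align}
\end{proposition}

\begin{proof}
We compute the terms in Lemma~\ref{weighted}.
Since $t\leq q$, we have $i+t(P-1)<(r+1)N$.
For $s<t$, Lemma~\ref{free and full} (1) shows that the term with index $s$ is
\begin{align*}
\dim_KS_{i+s(P-1)-sP}=\binom{i-s+2}{2}.
\end{align*}
By Lemma~\ref{free and full} (2) the terms with $s>t$ vanish.
By both parts of that lemma and Remark~\ref{construction} (3),
the term with index $t$ is
\begin{align*}
e-\sum_{s=0}^{t-1}\dim_KS_{i+t(P-1)-sP}.
\end{align*}
As $i+t(P-1)-sP=i-s+(t-s)(P-1)$, we obtain (\ref{exact}).

The bracket with index $s$ in (\ref{exact}) is the sum of
$(t-s)(P-1)$ consecutive integers beginning with $i-s+2$.
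Altogether there are $\delta_t$ such integers.
Each lies between $i-N$ and $i+N$, and each increases by one when $i$ does.
This gives the remaining assertions.
\end{proof}

\begin{example}\label{example}
Take $q=153$, $t=1$, $r=16$ and $r'=11$.
This is allowed, as $\binom{18}{2}=153\leq 156=2\binom{13}{2}$.
For $R=R(153,P)$ we get
\begin{align}\label{drop}
\Hilb(R,i)-\Hilb(R,i+1)=P-1\qquad\text{for } 15N\leq i<16N.
\end{align}
For $P=2$ the equations have degree $306$, and
\begin{align*}
\Hilb(R,i)=153\cdot 306^2-i-2\qquad\text{for } 4590\leq i\leq 4896.
\end{align*}
We have not tried to make these numbers small.
\end{example}

We can now prove the first main result.

\begin{theorem}\label{first theorem}
For a positive integer $n$ the following conditions are equivalent.
\begin{enumerate}
\item[$(i)$]
Some one-dimensional complete intersection of embedding dimension $n$
has a decreasing Hilbert function.
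\item[$(ii)$]
Some one-dimensional Gorenstein local ring of embedding dimension $n$
has a decreasing Hilbert function.
\item[$(iii)$]
$n\geq 4$.
\end{enumerate}
Moreover, for each $v$, the Hilbert function of $R(q,2)$ has $v$ valleys
if $q$ is sufficiently large.
\end{theorem}

\begin{proof}
(i) $\Rightarrow$ (ii) is clear.

(ii) $\Rightarrow$ (iii):
An equicharacteristic one-dimensional Cohen--Macaulay local ring
of embedding dimension at most three has a nondecreasing Hilbert function.
For $n\leq 2$ the ring is a hypersurface,
and for $n=3$ this is the theorem of Elias \cite{Elias}.

(iii) $\Rightarrow$ (i):
Take $R=R(153,P)$ with $N>n$,
and form $R'$ as in Remark~\ref{basic} (4) with $m=n-4$.
By (\ref{drop}) we have $\Hilb(R',16N-1)>\Hilb(R',16N)$.

For the last assertion let $R=R(q,2)$.
For $1\leq t\leq v+2$, let $r_t$ be the largest integer with $t\binom{r_t+2}{2}\leq q$.
Then $r_t=\sqrt{2q/t}+O(1)$ as $q\to\infty$.
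For $1\leq t\leq v+1$, Proposition~\ref{formula} applies
with $r=r_t$ and $r'=r_{t+1}+1$.
Its interval has the end points
\begin{align*}
\alpha_t=(r_{t+1}+5)N,\qquad \beta_t=r_tN.
\end{align*}
For large $q$ we have
$\alpha_{v+1}<\beta_{v+1}<\alpha_v<\cdots<\alpha_1<\beta_1$,
and $\Hilb(R,\alpha_t)>\Hilb(R,\beta_t)$.
For $t\leq v$, the estimate (\ref{estimate}) gives
\begin{align*}
\frac{e-\Hilb(R,\alpha_t)}{e-\Hilb(R,\beta_{t+1})}
\leq\frac{t}{t+2}\cdot\frac{r_{t+1}+6}{r_{t+1}-1},
\end{align*}
which is less than $1$ for large $q$.
Thus $\Hilb(R,\beta_{t+1})<\Hilb(R,\alpha_t)$,
and there are valleys at $\beta_{v+1},\ldots,\beta_2$.
\end{proof}

By Lemma~\ref{bertini}, the rings in (i) may be taken to be reduced.
We end this section with the Artinian case.

\begin{corollary}\label{artinian}
Among the Artinian complete intersections defined by four forms
in variables of degrees $1,1,1,2$ there are the following.
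\begin{enumerate}
\item[$(1)$]
For each $v\geq 1$, a ring whose $\Gm$-adic Hilbert function has $v$ valleys.
Its tangent cone does not have the weak Lefschetz property.
\item[$(2)$]
A ring without the Sperner property.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) The rings $R=R(q,2)$ and $R/Y_0^LR$ have the same Hilbert function
in degrees less than $L$.
Take $q$ and then $L$ large.
A standard graded algebra with the weak Lefschetz property has no valley,
since a linear form which is surjective in one degree
is surjective in all higher degrees.

(2) Let $R=R(153,2)$ and $A=R/Y_0^{4N}R$.
By Remark~\ref{construction} (3) we have $\dim_KA_{3N}=e$, and $A_j=0$ for $j\geq 7N$.
So the ideal $I=\bigoplus_{j\geq 3N}A_j$ has $\mu(I)\geq e$,
and $\Hilb(A,i)=0$ for $i\geq 7N$.
Let $0\leq i<7N$.
By Lemma~\ref{free and full} (1) the map $S\to G$ is injective in degree $i+1$.
Hence, in $G$, the piece of degree $i+1$ of $\Gm^{i+1}/Y_0\Gm^i$
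is $S_{i+1}/Y_0S_i\neq 0$.
Now Remark~\ref{basic} (3) gives $\Hilb(A,i)\leq\Hilb(R,i)<e\leq\mu(I)$.
\end{proof}

\section{Adjunction of roots and monomial curves}

Adjoining roots of the generators of an ideal
is a familiar device in multiplicity theory.
For us its merit is that it preserves complete intersections.
The next proposition shows that it turns the Hilbert function of an ideal,
after a smoothing, into the Hilbert function of a ring.
We write $\EE$ for expectation.

\begin{proposition}\label{roots}
Let $(B,\Gn)$ be a complete intersection
and $J=(y_1,\ldots,y_k)$ an $\Gn$-primary ideal, where $k\geq 2$.
Let $\xi$ be the sum of $k-1$ independent random variables,
each uniform on $[0,1]$, and put
\begin{align*}
\Psi(\theta)=\EE\,\Hilb(J,\lfloor\theta-\xi\rfloor)\qquad(\theta\in{\mathbb R}).
\end{align*}
Suppose that $\Psi(\theta_1)>\Psi(\theta_2)$ for some $\theta_1<\theta_2$.
If the integers $N_1,\ldots,N_k$ are sufficiently large
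and their ratios are sufficiently close to $1$, then
\begin{align*}
R=B[Y_1,\ldots,Y_k]/(Y_1^{N_1}-y_1,\ldots,Y_k^{N_k}-y_k)
\end{align*}
is a complete intersection of dimension $\dim B$ with a decreasing Hilbert function.
\end{proposition}

\begin{proof}
The ring $R$ is free over $B$ with basis $Y^a$, where $0\leq a_j<N_j$.
It is local with maximal ideal $\Gm=\Gn R+\Ga$, where $\Ga=(Y_1,\ldots,Y_k)$.
We have added $k$ variables and $k$ equations without changing the dimension,
so $R$ is a complete intersection.

Put $N=\min N_j$ and $N'=\max N_j$.
Fix $p\geq 1$ with $\Gn^p\subset J$, and assume $N\geq p$.
Then $\Gn^s\subset J^{\lfloor s/p\rfloor}\subset\Ga^{N\lfloor s/p\rfloor}\subset\Ga^{s-p}$
for all $s\geq 0$.
Since $\Gm^i=\sum_{s=0}^i\Gn^s\Ga^{i-s}$, it follows that
\begin{align}\label{sandwich}
\Ga^i\subset\Gm^i\subset\Ga^{i-p}.
\end{align}
Let $J_s$ be the ideal of $B$ generated by the products
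$y_1^{b_1}\cdots y_k^{b_k}$ with $\sum N_jb_j\geq s$.
As $\Ga^i$ is spanned over $B$ by the monomials in $Y$ of degree at least $i$, we have
\begin{align}\label{decomposition}
\Ga^i=\bigoplus_aJ_{i-|a|}Y^a,\qquad
J^{\lceil s/N\rceil}\subset J_s\subset J^{\lceil s/N'\rceil}.
\end{align}

Now let $N\to\infty$, $N'/N\to 1$ and $i/N\to\theta$.
If $a$ is chosen uniformly, then $|a|/N$ converges in distribution to $\xi+\xi_0$,
where $\xi_0$ is uniform on $[0,1]$ and independent of $\xi$.
This limit has a density.
Hence (\ref{sandwich}) and (\ref{decomposition}) give
\begin{align}\label{limit}
\frac{\lambda(\Gm,i)}{N_1\cdots N_k}\longrightarrow
\Phi(\theta):=\EE\,\lambda(J,\lceil\theta-\xi-\xi_0\rceil).
\end{align}
The function $u\mapsto\EE\,\lambda(J,\lceil u-\xi_0\rceil)$
is the piecewise linear interpolation of $\lambda(J,\cdot)$,
and its slope is $\Hilb(J,\lfloor u\rfloor)$.
Therefore $\Phi(\theta)=\int_{-\infty}^\theta\Psi(u)\,du$.
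The function $\Psi$ is continuous because $k\geq 2$.
So our hypothesis says that $\Phi$ is not convex.

If the Hilbert function of $R$ is nondecreasing, then $\lambda(\Gm,\cdot)$ is convex.
If this happened along a sequence with $N\to\infty$ and $N'/N\to 1$,
then $\Phi$ would be convex by (\ref{limit}), a contradiction.
\end{proof}

\begin{remark}\label{gluing}
For a numerical semigroup $\Gamma$ write
$K[[\Gamma]]=K[[\tau^c\mid c\in\Gamma]]$.
Let $c\in\Gamma$ be positive and prime to $N$.
Then
\begin{align*}
K[[\Gamma]][Y]/(Y^N-\tau^c)\cong K[[N\Gamma+{\mathbb N}c]],
\end{align*}
because $0,c,\ldots,(N-1)c$ are distinct modulo $N$.
This is the classical gluing construction of \cite{KW} and \cite{De}.
A semigroup obtained from ${\mathbb N}$ by repeating it is called {\em free}.
Its ring is a complete intersection.
\end{remark}

\begin{theorem}\label{second theorem}
There is a free numerical semigroup $\Gamma$ with at most seven generators
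such that the complete intersection $K[[\Gamma]]$ has a decreasing Hilbert function.
\end{theorem}

\begin{proof}
Put $L=200$ and
\begin{align*}
\Gamma_0=\langle 196,\ 196L+61,\ 196L+122\rangle,\qquad B=K[[\Gamma_0]].
\end{align*}
The semigroup $\Gamma_0$ is free.
Indeed it arises from $\langle 98,98L+61\rangle$
by Remark~\ref{gluing} with $N=2$ and the odd element $98L+(98L+61)$.
Choose $c>0$ such that $\Gamma_0$ contains all integers from $c$ on, and let
\begin{align*}
J=(\tau^c,\ \tau^{c+1},\ \tau^{c+14},\ \tau^{c+15})\subset B.
\end{align*}
Put $U_i=\{\alpha+14\beta\mid 0\leq\alpha,\beta\leq i\}$ and $\Gamma_i=\Gamma_0+U_i$.
Let $g_i$ be the number of elements of ${\mathbb N}\setminus\Gamma_i$.
The exponents occurring in $J^i$ form the set $ic+\Gamma_i$.
So Remark~\ref{basic} (3), with $x=\tau^c$, gives
\begin{align}\label{gaps}
\Hilb(J,i)=c-(g_i-g_{i+1}).
\end{align}

We claim that $U_9+\{0,61,122\}$ meets every residue class modulo $196$.
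An integer $u$ with $0\leq u\leq 195$ lies outside $U_9$ only if
$u\equiv 10,11,12$ or $13 \pmod{14}$, or if $140\leq u\leq 195$.
Consider the residues of $u$, $u-61$ and $u-122$ modulo $196$.
Their differences are $\pm 5$ and $\pm 4$ modulo $14$,
so at most one of them satisfies the first condition.
Their differences are $\pm 61$ and $\pm 74$ modulo $196$,
so at most one of them satisfies the second.
Hence one of the three lies in $U_9$, and the claim follows.

Let $9\leq i\leq 13$.
Then $U_i$ consists of $(i+1)^2$ distinct integers between $0$ and $195$,
and their residue classes contribute nothing to $g_i$.
In any other class, the least element of $\Gamma_i$ is at least $196L$.
By the claim it is at most $196L+122+195<196(L+2)$.
Such a class therefore contributes $L$ or $L+1$. Thus
\begin{align*}
g_i=L\bigl(196-(i+1)^2\bigr)+\varepsilon_i,\qquad 0\leq\varepsilon_i\leq 196.
\end{align*}
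By (\ref{gaps}) we obtain, for $i=9,10,11$,
\begin{align*}
\Hilb(J,i)-\Hilb(J,i+1)=-(g_i-2g_{i+1}+g_{i+2})\geq 2L-392>0.
\end{align*}

We apply Proposition~\ref{roots} with $k=4$.
Almost surely $\lfloor 12-\xi\rfloor\in\{9,10,11\}$, and hence $\Psi(12)>\Psi(13)$.
Put $C=6c(c+1)(c+14)(c+15)$,
and take $N_j=1+(M+j)C$ for $j=1,\ldots,4$, where $M$ is large.
These integers are prime to $C$.
They are pairwise coprime, since a prime dividing two of them would divide $C$.
Their ratios tend to $1$ as $M\to\infty$.
By Remark~\ref{gluing}, applied four times, the resulting ring is $K[[\Gamma]]$
for a free semigroup $\Gamma$ generated by seven elements.
\end{proof}

\section{Complete intersections of higher dimension}

If $R$ has a decreasing Hilbert function, then $R[[X]]$ does not,
since its Hilbert function consists of the partial sums of that of $R$.
We use instead an ideal of $R[[X]]$ whose Hilbert function
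contains $\Hilb(R,i)$ itself, with a large coefficient.

\begin{lemma}\label{product ideal}
Let $(R,\Gm)$ be a one-dimensional local ring, $x\in\Gm$ a nonzerodivisor,
and $e=\length(R/xR)$.
For $d\geq 2$ let $\Gn$ be the maximal ideal of $B=R[[X_2,\ldots,X_d]]$.
Put $\Gq=(x,X_2,\ldots,X_d)$ and $J=\Gq\Gn$.
Then for $i\geq 0$
\begin{align*}
\Hilb(J,i)=\binom{i+d-1}{d-1}\Hilb(R,i)+F(i),
\end{align*}
where, with $F(i)=0$ for $i<0$,
\begin{align*}
|F(i)-F(i-1)|\leq C_d\,e\,(i+1)^{d-2}
\end{align*}
for a constant $C_d$ depending only on $d$.
\end{lemma}

\begin{proof}
Write $h(i)=\Hilb(R,i)$.
By Remark~\ref{basic} (3) we have $0\leq h(i)\leq e$.
Since $x\in\Gm$, a power series belongs to $J^i=\Gq^i\Gn^i$ if and only if
each of its coefficients of degree $b$ in $X$ belongs to
\begin{align*}
I_{i,b}=
\begin{cases}
x^{i-b}\Gm^i & \text{if } b\leq i,\\
\Gm^{2i-b} & \text{if } b\geq i.
\end{cases}
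\end{align*}
The length of $I_{i,b}/I_{i+1,b}$ is $e+h(i)$ for $b\leq i$,
and is $h(2i-b)+h(2i-b+1)$ for $b>i$.
There are $\binom{b+d-2}{d-2}$ monomials of degree $b$.
So the stated formula holds with
\begin{align*}
F(i)=e\binom{i+d-1}{d-1}
+\sum_{s=-1}^{i-1}\binom{2i-s+d-2}{d-2}\bigl(h(s)+h(s+1)\bigr).
\end{align*}
On passing from $i-1$ to $i$, the first term changes by $e\binom{i+d-2}{d-2}$,
and the sum gains one term of size $O(e(i+1)^{d-2})$.
Each of its $i$ old terms changes by $O(e(i+1)^{d-3})$ if $d\geq 3$,
and is unchanged if $d=2$.
This proves the estimate.
\end{proof}

To use the lemma, the fall of $\Hilb(R,i)$ must take place on an interval
which is short compared with $i$.
We arrange this by adjoining $2T$ variables of square zero.
They delay the fall by $T$ steps, but blur it only over about $\sqrt{T}$ steps.

\begin{theorem}\label{third theorem}
For every $d\geq 1$ there is a complete intersection of dimension $d$
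with an isolated singularity and a decreasing Hilbert function.
For $d\geq 2$ it is a normal domain.
\end{theorem}

\begin{proof}
By Lemma~\ref{bertini} and Serre's criterion, it is enough to find any
complete intersection of dimension $d$ with a decreasing Hilbert function.
By Theorem~\ref{first theorem} we may assume $d\geq 2$.

Let $R=R(153,P)$, with $N=153P$ and $e=153N^2$, and put $T=\lfloor N^{3/2}\rfloor$.
We shall let $P\to\infty$.
All implied constants depend only on $d$. Put
\begin{align*}
R'=R[V_1,\ldots,V_{2T}]/(V_1^2,\ldots,V_{2T}^2),\qquad
e'=\length(R'/Y_0R')=2^{2T}e.
\end{align*}
Let $\beta$ be a binomial random variable with parameters $2T$ and $1/2$.
Remark~\ref{basic} (4) says that
\begin{align}\label{binomial}
\frac{\Hilb(R',i)}{e'}=\frac{\EE\,\Hilb(R,i-\beta)}{e}.
\end{align}

Apply Lemma~\ref{product ideal} to $R'$ and $x=Y_0$.
We get a complete intersection $B$ of dimension $d$,
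and an ideal $J$ of finite colength generated by $k=d(2T+d+3)$ elements.
Put $D=\binom{T+d-1}{d-1}$.
For all integers $i$ with $|i|=O(T)$, that lemma gives
\begin{align}\label{frozen}
\Hilb(J,i)=D\,\Hilb(R',i)+F(T)+O\bigl(e'T^{d-2}|i-T|\bigr).
\end{align}

Let $\xi$ and $\Psi$ be as in Proposition~\ref{roots},
with $\xi$ independent of $\beta$. Put
\begin{align*}
\eta_1=\left\lfloor\frac{k-1}{2}-\xi\right\rfloor,\qquad \eta=\eta_1+T-\beta.
\end{align*}
The variable $\xi$ has mean $(k-1)/2$ and variance $(k-1)/12$,
and $\beta$ has mean $T$ and variance $T/2$.
Hence $|\eta_1|=O(T)$, $\EE\,\eta_1^2=O(T)$ and $\EE\,\eta^2=O(T)$.
For an integer $a$ with $0\leq a\leq 16N$ put $\theta(a)=T+a+(k-1)/2$.
Then $\lfloor\theta(a)-\xi\rfloor=T+a+\eta_1$, and $\EE\,|a+\eta_1|=O(N)$.
So (\ref{binomial}) and (\ref{frozen}) yield
\begin{align}\label{psi}
\frac{\Psi(\theta(a))-F(T)}{e'D}
=\frac{\EE\,\Hilb(R,a+\eta)}{e}+O\Bigl(\frac{N}{T}\Bigr).
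\end{align}

Take the integers $a_1=15N+N/3$ and $a_2=15N+2N/3$.
If $|\eta|\leq N/3$, then $a_1+\eta$ and $a_2+\eta$ both lie between $15N$ and $16N$.
In this case (\ref{drop}) gives
\begin{align*}
\frac{\Hilb(R,a_1+\eta)-\Hilb(R,a_2+\eta)}{e}
=\frac{(P-1)N}{3e}\geq\frac{1}{6\cdot 153^2}.
\end{align*}
In every case the left side is at least $-1$.
By Chebyshev's inequality, the event $|\eta|>N/3$ has probability $O(T/N^2)$.
Thus (\ref{psi}) implies
\begin{align*}
\frac{\Psi(\theta(a_1))-\Psi(\theta(a_2))}{e'D}
\geq\frac{1}{6\cdot 153^2}-O\Bigl(\frac{T}{N^2}\Bigr)-O\Bigl(\frac{N}{T}\Bigr).
\end{align*}
Both error terms are $O(N^{-1/2})$.
Fix $P$ so large that the right side is positive.
Then Proposition~\ref{roots}, applied to $B$ and $J$, produces the required ring.
\end{proof}

The rings constructed for $d\geq 2$ have very large codimension.
By \cite{Pu} the codimension of any example is at least three,
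and by Theorem~\ref{first theorem} three is attained for $d=1$.
We do not know the least possible codimension for $d\geq 2$.

\begin{thebibliography}{99}

\bibitem{AM}
F. Arslan and P. Mete,
{\em Hilbert functions of Gorenstein monomial curves},
Proc. Amer. Math. Soc. {\bf 135} (2007), 1993--2002.

\bibitem{AMS}
F. Arslan, P. Mete and M. \c{S}ahin,
{\em Gluing and Hilbert functions of monomial curves},
Proc. Amer. Math. Soc. {\bf 137} (2009), 2225--2232.

\bibitem{BMMN}
M. Boij, J. Migliore, R. M. Mir\'o-Roig and U. Nagel,
{\em Lefschetz properties of complete intersections and maximal variation of hyperplane sections},
arXiv:2610.25521.

\bibitem{De}
C. Delorme,
{\em Sous-mono\"{\i}des d'intersection compl\`ete de $N$},
Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 9} (1976), 145--154.

\bibitem{Elias}
J. Elias,
{\em The conjecture of Sally on the Hilbert function for curve singularities},
J. Algebra {\bf 160} (1993), 42--49.

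\bibitem{Gr}
M. L. Green,
{\em Generic initial ideals},
Six Lectures on Commutative Algebra, Progr. Math. {\bf 166}, Birkh\"auser, 1998, 119--186.

\bibitem{GR}
S. K. Gupta and L. G. Roberts,
{\em Cartesian squares and ordinary singularities of curves},
Comm. Algebra {\bf 11} (1983), 127--182.

\bibitem{HMNW}
T. Harima, J. Migliore, U. Nagel and J. Watanabe,
{\em The weak and strong Lefschetz properties for Artinian $K$-algebras},
J. Algebra {\bf 262} (2003), 99--126.

\bibitem{HWW}
T. Harima, A. Wachi and J. Watanabe,
{\em The EGH conjecture and the Sperner property of complete intersections},
Proc. Amer. Math. Soc. {\bf 145} (2017), 1497--1503.

\bibitem{HW}
T. Harima and J. Watanabe,
{\em The weak Lefschetz property for $\Gm$-full ideals and componentwise linear ideals},
Illinois J. Math. {\bf 56} (2012), 957--966.

\bibitem{HeWa}
J. Herzog and R. Waldi,
{\em A note on the Hilbert function of a one-dimensional Cohen--Macaulay ring},
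Manuscripta Math. {\bf 16} (1975), 251--260.

\bibitem{OST}
A. Oneto, F. Strazzanti and G. Tamone,
{\em One-dimensional Gorenstein local rings with decreasing Hilbert function},
J. Algebra {\bf 489} (2017), 91--114.

\bibitem{EGH}
OpenAI,
{\em Commuting division-coefficient forms and the Artinian Eisenbud--Green--Harris conjecture},
preprint, 2026, github.com/openai/math.

\bibitem{Or}
F. Orecchia,
{\em One-dimensional local rings with reduced associated graded ring and their Hilbert functions},
Manuscripta Math. {\bf 32} (1980), 391--405.

\bibitem{Pu}
T. J. Puthenpurakal,
{\em The Hilbert function of a maximal Cohen--Macaulay module},
Math. Z. {\bf 251} (2005), 551--573.

\bibitem{Rossi}
M. E. Rossi,
{\em Hilbert functions of Cohen--Macaulay local rings},
Commutative Algebra and its Connections to Geometry,
Contemp. Math. {\bf 555}, Amer. Math. Soc., 2011, 173--200.

\bibitem{Sally}
J. D. Sally,
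{\em Numbers of Generators of Ideals in Local Rings},
Marcel Dekker, 1978.

\bibitem{Watanabe}
J. Watanabe,
{\em $\Gm$-full ideals},
Nagoya Math. J. {\bf 106} (1987), 101--111.

\bibitem{Watanabe2}
J. Watanabe,
{\em The Dilworth number of Artinian rings and finite posets with rank function},
Commutative Algebra and Combinatorics, Adv. Stud. Pure Math. {\bf 11}, 1987, 303--312.

\bibitem{KW}
K. Watanabe,
{\em Some examples of one dimensional Gorenstein domains},
Nagoya Math. J. {\bf 49} (1973), 101--109.

\end{thebibliography}

\end{document}
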